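\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\f}{\mathfrak}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Simple Lie groups without tempered lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A lattice $\Gamma$ in a simple Lie group $G$ is called tempered, or Ramanujan, if the complement of the constants in $L^2(\Gamma\bs G)$ is a tempered representation. We prove that a simple group of real rank at least two has no tempered cocompact lattice, unless its type is $A_n$, $D_4$, or $E_6$. The same holds for $\mathrm{Sp}(n,1)$ with $n\geq3$. In fact every cocompact lattice in these groups, maximal ones included, carries infinitely many non-tempered representations.
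\end{abstract}

\section{Introduction}

\subsection{Statement of the main results}
Let $G$ be a connected non-compact simple Lie group with finite center, $K$ a maximal compact subgroup, and $\f g=\f k\oplus\f p$ the Cartan decomposition. The \emph{type} of $G$ is that of a simple factor of $\f g_\C$. For a cocompact lattice $\Gamma\subset G$, the space $L^2(\Gamma\bs G)$ is a sum of irreducible representations with finite multiplicities. We call $\Gamma$ \emph{tempered} if all the non-trivial ones are tempered. The quotient is then the archimedean counterpart of a Ramanujan graph or complex.

The problem addressed here is which groups have such a lattice. The Ramanujan conjecture predicts that $\mathrm{SL}_n(\R)$ does when $n$ is prime. For many other groups it is known that non-tempered representations appear in sufficiently deep congruence subgroups. This leaves the problem open, since temperedness passes to larger lattices and the best candidates are the maximal ones. Our first result settles it for the following groups.

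\medskip
\textbf{Theorem A.} \emph{Assume that $G$ has real rank at least two and is not of type $A_n$, $D_4$, or $E_6$, or that $\f g=\f{sp}(n,1)$ with $n\geq3$. Then, for every cocompact lattice $\Gamma\subset G$, the space $L^2(\Gamma\bs G)$ contains infinitely many inequivalent non-tempered irreducible representations. The same holds for every cocompact arithmetic lattice when $\f g=\f{so}(n,1)$ with $n=4$, $n=6$, or $n\geq8$.}

\medskip
For most of these groups the failure is visible on the space $\Gamma\bs G/K$, by a margin independent of $\Gamma$. We write $\pi_\nu$ for the spherical representation with parameter $\nu$, normalized so that $\pi_\nu$ is tempered exactly when $\mathrm{Re}\,\nu=0$.

\medskip
\textbf{Theorem B.} \emph{Let $G$ be as in Theorem~A, of real rank at least two, and assume that $\f g$ is not $\f{so}(2n,2)$, $\f e_{7(-25)}$, or $\f e_{8(-24)}$. Then there is an explicit constant $\kappa_G>0$ such that, for every cocompact lattice $\Gamma$, the space $L^2(\Gamma\bs G)$ contains infinitely many inequivalent $\pi_\nu$ with}
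\[
\Vert\mathrm{Re}\,\nu\Vert^2\geq\kappa_G .
\]

The constant $\kappa_G$ is given in Definition~\ref{def-I} and Table~1. For $\mathrm{SO}(a,b)$ with $a>b\geq2$ and $a+b$ odd, we deduce in Subsection~\ref{sub-example} that the integrability exponent of every cocompact lattice is at least $a+b-2$.

The remaining groups of Theorem~A are handled by a non-vanishing theorem in which the lattice is fixed and the coefficients grow. Let $\sigma$ be an involution of $\f g$ commuting with the Cartan involution, with eigenspace decomposition $\f g=\f h\oplus\f q$. Let $H$ be the connected subgroup with Lie algebra $\f h$.

\medskip
\textbf{Theorem C.} \emph{Let $G$ be a real form of a simply connected complex group, and let $\sigma$ be admissible in the sense of Definition~\ref{def-adm}. Let $\Gamma$ be a cocompact lattice such that $\Gamma\cap H$ is cocompact in $H$. Put $R:=\dim(\f p\cap\f q)$, and let $E_m$ be the finite-dimensional representations of Definition~\ref{def-psi}. Then, for a set of integers $m$ of positive lower density, there is an irreducible $\pi_m\subset L^2(\Gamma\bs G)$ with}
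\[
H^R(\f g,K;\pi_m\otimes E_m^*)\neq0 .
\]

When $G$ and $K$ have equal rank, admissibility just means $\mathrm{rank}\,G/H=\mathrm{rank}\,K/(K\cap H)$.

We do not decide the existence of tempered lattices in the types $A_n$, $D_4$, $E_6$, in $\mathrm{Sp}(2,1)$ and $F_{4(-20)}$, or among the non-arithmetic lattices of $\mathrm{SO}(n,1)$. The representations we find may have large Casimir eigenvalue, so no bound for the first Laplace eigenvalue is claimed.

\subsection{Related results}
Non-tempered cusp forms were found by Howe and Piatetski-Shapiro~\cite{HPS} and by Kurokawa~\cite{Ku}. Burger, Li, and Sarnak~\cite{BLS} showed that for a rational subgroup $H$, the spectrum of $L^2(G/H)$ lies in the closure of the union of the spectra of all congruence subgroups. Non-tempered cohomology was constructed by Millson and Raghunathan~\cite{MR}, Tong and Wang~\cite{TW}, and Li~\cite{Li92}. These general results allow the passage to a subgroup of finite index. The point of our theorems is that the lattice is prescribed. For the non-archimedean existence problem, see the constructions in type $A$ in~\cite{LSV} and~\cite{DMZ}.

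Several ingredients of our proofs are known. The constraint in Lemma~\ref{lem-inf} is an easy part of Knop's theory~\cite{Kn}; its $p$-adic analogue is due to Sakellaridis~\cite{Sa}. Periods were played against constraints on distinguished forms in~\cite{RS} and~\cite{BM}. The functions of Section~\ref{sec-poincare} are those of Flensted-Jensen~\cite{FJ}. Their Poincar\'e series appear in~\cite{TW}, and Kassel and Kobayashi~\cite{KK} proved non-vanishing for large parameters when the discrete group acts properly on $G/H$. In Proposition~\ref{prop-nonzero} we split the exponent, and combine a displacement bound with a counting bound, as Friedman, Jorgenson, and Kramer do for Fuchsian groups in~\cite[Proposition~3.8]{FJK}.

\subsection{Outline of the paper}
Section~2 fixes notation and lists the results we quote. Section~3 shows that a compact orbit of a large subgroup forces non-tempered spherical spectrum. Section~4 estimates Poincar\'e series of large weight attached to such an orbit. In Section~5 we construct the orbits and prove Theorems~A, B, and~C. The appendix contains the case-by-case data.

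\section{Preliminaries}
This section gathers the standard facts used below. All norms come from the Killing form.

\subsubsection*{Spherical representations.}
Let $\f a\subset\f p$ be maximal abelian, and let $\f m$ be its centralizer in $\f k$. Extend $\f a$ to a Cartan subalgebra, and denote by $W$ the Weyl group of $\f g_\C$. Let $\rho_{\f g}$ and $\rho_{\f m}$ be the half-sums of the positive roots of $\f g_\C$ and $\f m_\C$. Real parts are taken with respect to the real span of the roots. For $\nu\in\f a_\C^*$, the representation $\pi_\nu$ has infinitesimal character $\Lambda=\nu+\rho_{\f m}$, so that
\begin{equation}\label{eq-re}
\Vert\mathrm{Re}\,\Lambda\Vert^2=\Vert\mathrm{Re}\,\nu\Vert^2+\Vert\rho_{\f m}\Vert^2 .
\end{equation}

\subsubsection*{Relative Lie algebra cohomology.}
Let $\pi$ be irreducible and unitary, and let $E$ be irreducible and finite-dimensional. If the Casimir element acts on both by the same scalar, then by~\cite[II.3.1]{BW}
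\begin{equation}\label{eq-coh}
H^j(\f g,K;\pi\otimes E^*)=\mathrm{Hom}_K\big(\textstyle\bigwedge^j\f p_\C\otimes E,\pi\big).
\end{equation}
Put $\ell_0:=\mathrm{rank}\,\f g_\C-\mathrm{rank}\,\f k_\C$. If $\pi$ is tempered, then by~\cite[III.5]{BW}
\begin{equation}\label{eq-temp}
H^j(\f g,K;\pi\otimes E^*)=0\qquad\text{for}\quad 2j<\dim\f p-\ell_0 .
\end{equation}

\subsubsection*{Arithmetic lattices.}
In real rank at least two, and in $\mathrm{Sp}(n,1)$ for $n\geq2$, all lattices are arithmetic~\cite{Ma,Co,GS}. Theorems~A and~B are insensitive to the center, because we may enlarge $\Gamma$ so as to contain it. In proving them we may therefore assume that
\[
G=\mathbf G(F_v),\qquad\Gamma\ \text{is commensurable with}\ \mathbf G(\mathcal O_F).
\]
Here $F$ is a number field, $v$ is an archimedean place, and $\mathbf G$ is a simply connected, absolutely almost simple $F$-group which is compact at the other archimedean places. As $\Gamma$ is cocompact, $\mathbf G$ is anisotropic over $F$.

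\subsubsection*{Compact orbits.}
If $\mathbf H\subset\mathbf G$ is a connected reductive $F$-subgroup, then $\mathbf H$ is anisotropic as well. By the compactness criterion~\cite[Chapter~4]{PR}, the group $\Gamma\cap H$ is cocompact in $H:=\mathbf H(F_v)^\circ$. This holds for every $\Gamma$ in the commensurability class. We always choose $K$ so that the Cartan involution $\theta$ preserves $H$. With $o:=eK$, the orbit $Ho$ is then totally geodesic in $G/K$.

\section{Periods of spherical representations}
In this section, $H\neq G$ is the identity component of a reductive algebraic subgroup, and $\Gamma$ is a cocompact lattice with $\Gamma\cap H$ cocompact in $H$. We study the period
\[
\mathcal P(\varphi):=\int_{(\Gamma\cap H)\bs H}\varphi(h)\,\mathrm dh\qquad\big(\varphi\in C^\infty(\Gamma\bs G)\big).
\]

\subsection{A constraint on infinitesimal characters}
We first locate the representations on which $\mathcal P$ can be non-zero.

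\begin{defn}\label{def-I}
Let $I$ be the set of simple roots of $\f g_\C$ which are orthogonal to the highest weight of every irreducible finite-dimensional module having a non-zero $\f h$-fixed vector. Let $\rho_I$ be the half-sum of the positive roots spanned by $I$, and put
\[
\kappa(G,H):=\Vert\rho_I\Vert^2-\Vert\rho_{\f m}\Vert^2 .
\]
For the subgroup $H$ of Table~1 we write $\kappa_G:=\kappa(G,H)$.
\end{defn}

\begin{lem}\label{lem-inf}
Let $\pi\subset L^2(\Gamma\bs G)$ be irreducible with infinitesimal character $\Lambda$, and assume that $\mathcal P$ does not vanish on its smooth vectors. Then $-\Lambda\in W(\rho_{\f g}+I^\perp)$. In particular, $\Vert\mathrm{Re}\,\Lambda\Vert\geq\Vert\rho_I\Vert$.
\end{lem}
\begin{proof}
The set $Z:=W(\rho_{\f g}+I^\perp)$ is Zariski closed and $W$-stable, so it is the common zero set of $W$-invariant polynomials. Let $z$ be a central element of $U(\f g_\C)$ whose Harish-Chandra polynomial $p_z$ vanishes on $Z$. By the definition of $I$, the element $z$ kills every irreducible finite-dimensional module with an $\f h$-fixed vector.

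Let $G_\C$ be the simply connected group with Lie algebra $\f g_\C$, and $H_\C$ its connected subgroup with Lie algebra $\f h_\C$. We have shown that $z$ kills all regular functions on $G_\C/H_\C$. This variety is smooth and affine, so regular functions realize every finite jet at the base point. Hence $z\in U(\f g_\C)\f h$.

The transpose of $z$ therefore lies in $\f hU(\f g_\C)$, and $\mathcal P$ vanishes on its image. It acts on $\pi$ by the scalar $p_z(-\Lambda)$, which must be zero. Thus $-\Lambda\in Z$. Finally, the orthogonal projection of any element of $\rho_{\f g}+I^\perp$ to the span of $I$ equals $\rho_I$, which gives the inequality.
\end{proof}

\subsection{Non-vanishing of the periods}
We now use that the orbit has positive codimension in $\Gamma\bs G/K$.

\begin{prop}\label{prop-sph}
The space $L^2(\Gamma\bs G)$ contains infinitely many inequivalent $\pi_\nu$ on which $\mathcal P$ does not vanish. Each of them satisfies $\Vert\mathrm{Re}\,\nu\Vert^2\geq\kappa(G,H)$.
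\end{prop}
\begin{proof}
Choose an orthonormal basis $\{\varphi_j\}$ of $L^2(\Gamma\bs G/K)$ whose members generate irreducible representations. The period defines a non-zero measure on $\Gamma\bs G/K$, supported on the image of $Ho$. Since $\f p$ generates $\f g$, we have $\f h\cap\f p\neq\f p$, so this image has volume zero.

If $\mathcal P(\varphi_j)$ vanished for all but finitely many $j$, the measure would have the smooth density $\sum_j\mathcal P(\varphi_j)\overline{\varphi_j}$, which is impossible. As multiplicities are finite, the first claim follows. The second follows from Lemma~\ref{lem-inf} and~\eqref{eq-re}.
\end{proof}

\section{Poincar\'e series of large weight}\label{sec-poincare}
In this section, $G$ is a real form of a simply connected complex group $G_\C$, and $\sigma$, $H$, $\Gamma$ are as in Theorem~C. Our goal is to sum eigenfunctions on $G/H$ over the set $\Sigma:=\Gamma H/H$ and to show that the sums do not vanish.

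\subsection{The functions of Flensted-Jensen}
We begin by describing the functions to be summed. Suppose that $\f k\cap\f q$ contains a subspace $i\f b$ which is maximal abelian in $\f q$. A choice of positive roots of $\f b$ gives
\[
\f g_\C=\bar{\f u}\oplus\f l\oplus\f u,\qquad\f l=\f b_\C\oplus(\f l\cap\f h_\C),
\]
where $\f l$ is the centralizer of $\f b$. The involution $\theta$ preserves the three summands, whereas $\sigma$ interchanges $\f u$ and $\bar{\f u}$. Since $\f l\cap\f p_\C\subset\f h_\C$, it follows that
\begin{equation}\label{eq-R}
\dim(\f u\cap\f p_\C)=\dim(\f p\cap\f q)=R .
\end{equation}
Let $2\rho$ and $2\rho_c$ be the traces of $\f b$ on $\f u$ and on $\f u\cap\f k_\C$. We extend linear forms on $\f b$ to $\f l$ by zero on $\f l\cap\f h_\C$. The trace of $\f l\cap\f k_\C$ on $\f u\cap\f p_\C$ changes sign under $\sigma$, so it equals $2\rho-2\rho_c$.

\begin{defn}\label{def-adm}
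The involution $\sigma$ is \emph{admissible} if a subspace $\f b$ as above exists and $2\rho-2\rho_c$ is an integral weight of $G_\C$. If $\ell_0=0$, the second condition is automatic, because $2\rho-2\rho_c$ is then a sum of roots.
\end{defn}

Let $K^d$, $H^d$, and $G^d$ be the connected subgroups of $G_\C$ with Lie algebras
\[
\f k^d=(\f k\cap\f h)+i(\f p\cap\f h),\qquad\f h^d=(\f k\cap\f h)+i(\f k\cap\f q),\qquad\f g^d=\f k^d+i(\f k\cap\f q)+(\f p\cap\f q).
\]
The group $H^d$ is a real form of $K_\C$ with maximal compact subgroup $K\cap H$. We have an Iwasawa decomposition $G^d=K^d\exp(\f b)N$ with $\mathrm{Lie}(N)=\f u\cap\f g^d$, and we write $b(x)\in\f b$ for the middle component of $x$.

On finite-dimensional $G_\C$-modules we use inner products that are invariant under $\f k+i\f p$ and linear in the first variable. By the Cartan--Helgason theorem, the highest weights $\eta$ of the irreducible modules with an $\f h$-fixed vector lie in $\f b^*$, and they span the dominant chamber as a cone. A unit highest weight vector $w_\eta$ of such a module is killed by $\f u+(\f l\cap\f h_\C)$, is not orthogonal to the fixed vector, and satisfies
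\begin{equation}\label{eq-norm}
\Vert xw_\eta\Vert=e^{\langle\eta,b(x)\rangle}\qquad(x\in G^d).
\end{equation}
We fix one such weight $\omega$ which is strictly dominant on $\f b$, and put $w:=w_\omega$.

\begin{defn}\label{def-psi}
For $m\geq1$, let $\tau_m$ be the irreducible $K$-module generated by $v_m:=w^{\otimes2m}$, and let $d_m$ be its dimension. Put $\xi_m:=2m\omega+2\rho_c$ and
\[
\Psi_m^d(x):=\int_{K\cap H}e^{-\langle\xi_m,b(x^{-1}l)\rangle}\,\tau_m(l)v_m\,\mathrm dl\qquad(x\in G^d),
\]
where the measure has mass one. For large $m$, let $E_m$ be the irreducible $G_\C$-module with highest weight $\xi_m-2\rho$.
\end{defn}

The number $d_m$ grows at most polynomially, by Weyl's formula. Being a Poisson transform, $\Psi^d_m$ is an eigenfunction of the Casimir element, with eigenvalue
\begin{equation}\label{eq-cas}
c_m:=\langle\xi_m,\xi_m-2\rho\rangle .
\end{equation}
This is also the Casimir eigenvalue of $E_m$.

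The integrand makes sense for $l\in H^d$, and it transforms on the right under $\exp(\f b)(N\cap H^d)$ by the character $e^{-2\rho_c}$. Its integral is therefore unchanged by left translations in $H^d$, which gives $\Psi_m^d(hx)=\tau_m(h)\Psi_m^d(x)$ for $h\in H^d$. By Flensted-Jensen's duality theorem~\cite[\S2]{FJ}, the formula
\begin{equation}\label{eq-psi}
\Psi_m(k\exp(Y)H):=\tau_m(k)\Psi_m^d(\exp Y)\qquad(k\in K,\ Y\in\f p\cap\f q)
\end{equation}
then defines a smooth $K$-equivariant function on all of $G/H$, with the same Casimir eigenvalue $c_m$.

\subsection{Concentration on the compact orbit}
We next show that $\Psi_m$ is exponentially small off $KH/H$, and we compute it on that orbit.

\begin{defn}
For $x=gH$, the \emph{displacement} of $x$ is $r(x):=\mathrm{dist}(o,gHo)$. If $x=k\exp(Y)H$ as in~\eqref{eq-psi}, then $r(x)=\Vert Y\Vert$.
\end{defn}

\begin{lem}\label{lem-decay}
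There are $c>0$ and $m_0$ such that the bound
\[
\Vert\Psi_m(x)\Vert\leq\cosh(c\,r(x))^{-(m-m_0)}
\]
holds for all $m\geq m_0$ and $x\in G/H$.
\end{lem}
\begin{proof}
Let $Y\in\f p\cap\f q$, and let $\eta$ be as in~\eqref{eq-norm}. As $\theta$ fixes $\f b$ and preserves $\f u$ and $\f l\cap\f h_\C$, it is implemented on the module by a unitary operator fixing $w_\eta$. This operator anticommutes with the Hermitian operator $Y$. Hence
\begin{equation}\label{eq-cosh}
e^{2\langle\eta,b(\exp Y)\rangle}=\langle\cosh(2Y)w_\eta,w_\eta\rangle\geq\cosh\big(2\Vert Yw_\eta\Vert\big),
\end{equation}
by Jensen's inequality for the convex function $t\mapsto\cosh(2\sqrt t)$. In particular, $\langle\xi,b(\exp Y)\rangle\geq0$ for every dominant $\xi\in\f b^*$.

If $Yw=0$, then $Y\in\f l+\f u$, because $\omega$ is strictly dominant. From $\sigma Y=-Y$ we get $Y\in\f b_\C\subset\f k_\C$, and so $Y=0$. Thus $2\Vert Yw\Vert\geq c\Vert Y\Vert$ for some $c>0$.

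Choose $m_0$ with $\xi_{m_0}$ dominant. Since $\xi_m=\xi_{m_0}+2(m-m_0)\omega$, inequality~\eqref{eq-cosh} gives
\[
e^{-\langle\xi_m,b(\exp Y)\rangle}\leq\cosh(c\Vert Y\Vert)^{-(m-m_0)} .
\]
For $l\in K\cap H$ we have $b(\exp(-Y)l)=b(\exp(-\mathrm{Ad}(l^{-1})Y))$. The same bound therefore holds for the integrand in Definition~\ref{def-psi}, and the lemma follows.
\end{proof}

\begin{lem}\label{lem-main}
Put $\Phi(kH):=\langle k\sigma(k)^{-1}w,w\rangle$ for $k\in K$, so that $|\Phi|\leq1$ and $\Phi(eH)=1$. Then there are numbers $a_m\geq1/d_m$ such that
\[
\langle\Psi_m(kH),v_m\rangle=a_m\,\Phi(kH)^m\qquad(k\in K).
\]
\end{lem}
\begin{proof}
The vector $v_m^0:=\Psi_m(eH)$ is the orthogonal projection of $v_m$ to the $(K\cap H)$-fixed vectors. It is non-zero, since $w$ is not orthogonal to the $\f h$-fixed vector. Put $a_m:=\Vert v_m^0\Vert^2$, and consider the holomorphic functions
\[
k\mapsto a_m^{-1}\langle\tau_m(k)v_m^0,v_m\rangle\qquad\text{and}\qquad k\mapsto\langle k\sigma(k)^{-1}w,w\rangle^m
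\]
on $K_\C$. Both equal $1$ at the identity and are right invariant under $K\cap H$. On the left, both are invariant under $\sigma(N)\cap H^d$ and transform under $\exp(\f b)$ by $e^{2m\omega}$. By the Iwasawa decomposition they agree on $H^d$, and hence on $K_\C$.

This proves the formula. Schur orthogonality now gives $a_m/d_m=a_m^2\int_K|\Phi(kH)|^{2m}\,\mathrm dk\leq a_m^2$.
\end{proof}

\subsection{Non-vanishing of the series}
It remains to sum over $\Sigma$, for which a crude counting bound suffices.

\begin{lem}\label{lem-count}
There are $A,C>0$ such that $\#\{x\in\Sigma\mid r(x)\leq t\}\leq Ce^{At}$ for all $t\geq0$.
\end{lem}
\begin{proof}
There is a $D$ such that every point of $Ho$ lies within distance $D$ of $(\Gamma\cap H)o$. Each $x$ being counted thus has a representative $\gamma\in\Gamma$ with $\mathrm{dist}(o,\gamma o)\leq t+D$. The number of such $\gamma$ is at most a constant times the volume of a ball of radius $t+D+1$.
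\end{proof}

\begin{prop}\label{prop-nonzero}
For large $m$, the series
\[
P_m(g):=\sum_{x\in\Sigma}\Psi_m(g^{-1}x)
\]
converges locally uniformly. It is a function on $\Gamma\bs G$ with Casimir eigenvalue $c_m$, and it satisfies $P_m(gk)=\tau_m(k)^{-1}P_m(g)$. The set of $m$ with $P_m\neq0$ has positive lower density.
\end{prop}
\begin{proof}
By Lemma~\ref{lem-count} we may fix $m_1>m_0$ such that
\[
B:=\sum_{x\in\Sigma}\cosh(c\,r(x))^{-(m_1-m_0)}<\infty .
\]
Since $|r(g^{-1}x)-r(x)|\leq\mathrm{dist}(o,go)$, Lemma~\ref{lem-decay} gives locally uniform convergence for $m\geq m_1$. The equivariance properties pass to the sum, and so does the eigenvalue equation, in the sense of distributions.

The set $\Sigma_0:=\{x\in\Sigma\mid r(x)=0\}$ is finite and contains $eH$. By Lemma~\ref{lem-count} there is an $s>1$ with $\cosh(c\,r(x))\geq s$ on $\Sigma\setminus\Sigma_0$. Writing $m-m_0=(m-m_1)+(m_1-m_0)$, we obtain
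\[
\sum_{x\in\Sigma\setminus\Sigma_0}\Vert\Psi_m(x)\Vert\leq Bs^{-(m-m_1)} .
\]
Together with Lemma~\ref{lem-main}, this yields
\[
\bigg|a_m^{-1}\langle P_m(e),v_m\rangle-\sum_{x\in\Sigma_0}\Phi(x)^m\bigg|\leq B\,d_m\,s^{-(m-m_1)},
\]
and the right-hand side tends to zero. The finite sum on the left is bounded in $m$. Its Ces\`aro means converge to $\#\{x\in\Sigma_0\mid\Phi(x)=1\}$, which is at least $1$. Hence $P_m(e)\neq0$ for a set of $m$ of positive lower density.
\end{proof}

\section{Main results}
We now prove the three theorems of the introduction, and we close with the odd orthogonal groups as an explicit example.

\subsection{Cohomology of a fixed lattice}
The following statement contains Theorem~C.

\begin{thm}\label{thm-C}
Under the hypotheses of Theorem~C, for a set of $m$ of positive lower density there is an irreducible $\pi_m\subset L^2(\Gamma\bs G)$ with Casimir eigenvalue $c_m$ and $H^R(\f g,K;\pi_m\otimes E_m^*)\neq0$. If
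\begin{equation}\label{eq-cond}
\dim(\f p\cap\f h)-\dim(\f p\cap\f q)>\ell_0,
\end{equation}
then the $\pi_m$ are non-tempered, and infinitely many of them are inequivalent.
\end{thm}
\begin{proof}
Take a large $m$ with $P_m\neq0$. The map $u\mapsto\langle u,P_m(\cdot)\rangle$ embeds $\tau_m$ in the $c_m$-eigenspace of the Casimir element in $L^2(\Gamma\bs G)$. Some irreducible constituent $\pi_m$ thus has eigenvalue $c_m$ and contains $\tau_m$.

By~\eqref{eq-R}, the space $\bigwedge^R(\f u\cap\f p_\C)$ is a line. Its tensor product with the highest weight line of $E_m$ is killed by $\f u\cap\f k_\C$, and $\f l\cap\f k_\C$ acts on it by
\[
(2\rho-2\rho_c)+(\xi_m-2\rho)=2m\omega .
\]
Hence $\tau_m$ occurs in $\bigwedge^R\f p_\C\otimes E_m$, and~\eqref{eq-coh} gives the non-vanishing.

Condition~\eqref{eq-cond} says that $2R<\dim\f p-\ell_0$, so $\pi_m$ is not tempered by~\eqref{eq-temp}. The last claim holds because $c_m\to\infty$ by~\eqref{eq-cas}.
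\end{proof}

\subsection{Rational subgroups}
We next show that the required compact orbits exist for every arithmetic structure. We keep the notation $\mathbf G$, $F$, $v$ of Section~2.

\begin{lem}\label{lem-rational}
Let $\mathbf G$ be anisotropic, of type $B_n$ or $C_n$ with $n\geq2$, $D_n$ with $n\geq5$, $E_7$, $E_8$, $F_4$, or $G_2$.
\begin{itemize}
\item[\rm(1)] There is a connected reductive $F$-subgroup $\mathbf H$ of the type listed in Table~1.
\item[\rm(2)] If $\f g$ appears in Table~2, there is an involution of $\mathbf G$ over $F$ whose fixed algebra in $\f g$ is the algebra $\f h$ listed there.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Classical types.} By~\cite[\S2.3]{PR}, the group $\mathbf G$ is isogenous to the connected isometry group of a space $V$ of the following kind. In type $B_n$ it is quadratic. In type $C_n$ it is Hermitian over a quaternion algebra. In type $D_n$ it is either quadratic, or skew-Hermitian over a quaternion algebra.

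Choose a non-degenerate subspace $V_0$, of dimension two in the quadratic case of type $D_n$, and of rank one otherwise. Conjugation by the map which is $-1$ on $V_0$ and $1$ on $V_0^\perp$ defines an involution of $\mathbf G$ over $F$. Its fixed group is the one required in~(1).

For~(2), we use the density of $V$ in $V\otimes F_v$ to make $V_0\otimes F_v$ positive definite, the signature being written as in Table~2. In the skew-Hermitian case the quaternion algebra splits at $v$, and $V_0\otimes F_v$ corresponds to a real plane, which we take positive definite.

\emph{Exceptional types.} These groups split over a quadratic extension $F'/F$; see~\cite[Chapter~6]{PR}. Intersect a Borel subgroup over $F'$ with its Galois conjugate. The result is a solvable $F$-group containing a maximal torus. It has no unipotent radical, as $\mathbf G$ is anisotropic, so it is a maximal $F$-torus $\mathbf T$ split by $F'$.

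The non-trivial element of $\mathrm{Gal}(F'/F)$ fixes no non-zero character of $\mathbf T$, and therefore acts by $-1$. Consequently, every connected reductive subgroup containing $\mathbf T$ is defined over $F$. The subgroups in Table~1 have full rank, which proves~(1).

In~(2) the group $G$ is real and not split, so $F'\otimes F_v=\C$ and $\mathbf T(F_v)$ is compact. Choose $K$ containing $\mathbf T(F_v)$, and take a root $\alpha$ of the simple factor $E_6$, respectively $E_7$, of $K$. The element $\alpha^\vee(-1)$ has order two, so it lies in $\mathbf T(F)$. Conjugation by it is the involution of Table~2.
\end{proof}

\subsection{Non-existence of tempered lattices}
We can now combine the two mechanisms.

\begin{proof}[Proof of Theorem B]
Part~(1) of Lemma~\ref{lem-rational} provides a subgroup $H$ as in Table~1 such that $\Gamma\cap H$ is cocompact in $H$. Proposition~\ref{prop-sph} gives infinitely many $\pi_\nu$ with $\Vert\mathrm{Re}\,\nu\Vert^2\geq\kappa_G$. The inequality $\kappa_G>0$ is checked in Lemma~\ref{lem-kappa}.
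\end{proof}

\begin{proof}[Proof of Theorem A]
The Lie algebras which occur in Theorem~A but not in Theorem~B are exactly those of Table~2. For them, part~(2) of Lemma~\ref{lem-rational} provides an involution $\sigma$ such that $\Gamma\cap H$ is cocompact in $H$. Choose $\theta$ commuting with $\sigma$. By Lemma~\ref{lem-table}, the involution $\sigma$ is admissible and satisfies~\eqref{eq-cond}. Theorem~\ref{thm-C} completes the proof.
\end{proof}

\subsection{The odd orthogonal groups}\label{sub-example}
Here we measure the failure of temperedness in one family. Let $p(\Gamma)$ be the infimum of the $p\geq2$ such that the $K$-finite matrix coefficients of all non-trivial irreducible constituents of $L^2(\Gamma\bs G)$ lie in $L^p(G)$. A tempered lattice would have $p(\Gamma)=2$.

\begin{thm}
Let $\f g=\f{so}(a,b)$ with $a>b\geq2$ and $a+b=2n+1$. Then every cocompact lattice satisfies $p(\Gamma)\geq a+b-2$.
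\end{thm}
\begin{proof}
Take a non-trivial $\pi_\nu$ from Proposition~\ref{prop-sph}, with $H$ as in Table~1. Here $I$ has type $B_{n-1}$. By Lemma~\ref{lem-inf}, one of the standard coordinates of $\nu+\rho_{\f m}$ equals $\pm(n-\frac32)$. The coordinates of $\rho_{\f m}$ are at most $n-b-\frac12<n-\frac32$, so this coordinate belongs to $\nu$.

If the spherical function of $\pi_\nu$ lies in $L^p(G)$, then $\mathrm{Re}\,\nu$ lies in $1-2/p$ times the convex hull of the Weyl orbit of the half-sum of the positive restricted roots~\cite[Chapter~VIII]{Kp}. The largest coordinate of that half-sum is $n-\frac12$. Hence $n-\frac32\leq(1-2/p)(n-\frac12)$, that is, $p\geq2n-1$.
\end{proof}

For $b\geq4$, Li~\cite{Li95} showed that $a+b-2$ bounds the integrability exponent of every infinite-dimensional irreducible unitary representation. So equality holds in that range: every cocompact lattice has the worst exponent that the group allows.

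\section{Appendix}
We record here the root data used in Section~5, numbering the fundamental weights as Bourbaki does.

\subsection{Data for the spherical case}
The third column below lists the fundamental weights which occur in highest weights of modules with an $\f h$-fixed vector; see~\cite{Kr}. The symbol $T$ denotes a one-dimensional torus.
\begin{center}
\begin{tabular}{llll}
type of $G$ & type of $H$ & weights & type of $I$\\ \hline
$B_n$ & $D_n$ & $\varpi_1$ & $B_{n-1}$\\
$C_n$ & $C_1\times C_{n-1}$ & $\varpi_2$ & $A_1\times C_{n-2}$\\
$D_n$ & $T\times D_{n-1}$ & $\varpi_1,\varpi_2$ & $D_{n-2}$\\
$E_7$ & $T\times E_6$ & $\varpi_1,\varpi_6,\varpi_7$ & $D_4$\\
$E_8$ & $A_1\times E_7$ & $\varpi_1,\varpi_6,\varpi_7,\varpi_8$ & $D_4$\\
$F_4$ & $B_4$ & $\varpi_4$ & $B_3$\\
$G_2$ & $A_2$ & $\varpi_1$ & $A_1$
\end{tabular}\\[2mm]
Table 1
\end{center}

\begin{lem}\label{lem-kappa}
For the groups of Theorem~B we have $\kappa_G>0$.
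\end{lem}
\begin{proof}
If $G$ is split or complex, then $\rho_{\f m}=0$ while $I$ is non-empty. Five cases remain.

For $\f{so}(2n+1-b,b)$ with $2\leq b\leq n$, the algebra $\f m$ has type $B_{n-b}$, which is smaller than $B_{n-1}$. For $\f{so}(2n-b,b)$ with $3\leq b\leq n$, it has type $D_{n-b}$, which is smaller than $D_{n-2}$.

For $\f{sp}(n-b,b)$ with $2\leq b\leq n/2$, it has type $A_1^b\times C_{n-2b}$. In standard coordinates, $\kappa_G$ is a positive multiple of
\[
\sum_{j=n-2b+1}^{n-2}j^2-\frac{b-1}{2}\ \geq\ \frac{3(b-1)}2 .
\]

For $\f{so}^*(2n)$ with $n\geq5$, it has type $A_1^{\lfloor n/2\rfloor}$. In standard coordinates, $\Vert\rho_{\f m}\Vert^2\leq n/4<(n-3)^2\leq\Vert\rho_I\Vert^2$.

For $\f e_{7(-5)}$, it has type $A_1^3$. With roots of squared length $2$, we get $\Vert\rho_{\f m}\Vert^2=3/2$ and $\Vert\rho_I\Vert^2=14$.
\end{proof}

\subsection{Data for the remaining groups}
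In the next table, ``rank'' is the rank of the symmetric space $G/H$.
\begin{center}
\begin{tabular}{llcccc}
$\f g$ & $\f h$ & rank & $\dim\f p\cap\f h$ & $\dim\f p\cap\f q$ & $\ell_0$\\ \hline
$\f{so}(2n,1)$, $n\geq2$ & $\f{so}(2n-1,1)$ & 1 & $2n-1$ & 1 & 0\\
$\f{so}(2n+1,1)$, $n\geq4$ & $\f{so}(2)\oplus\f{so}(2n-1,1)$ & 2 & $2n-1$ & 2 & 1\\
$\f{so}(2n,2)$, $n\geq4$ & $\f{so}(2)\oplus\f{so}(2n-2,2)$ & 2 & $4n-4$ & 4 & 0\\
$\f{sp}(n,1)$, $n\geq3$ & $\f{sp}(1)\oplus\f{sp}(n-1,1)$ & 1 & $4n-4$ & 4 & 0\\
$\f e_{7(-25)}$ & $\f{su}(2)\oplus\f{so}^*(12)$ & 4 & 30 & 24 & 0\\
$\f e_{8(-24)}$ & $\f{su}(2)\oplus\f e_{7(-5)}$ & 4 & 64 & 48 & 0
\end{tabular}\\[2mm]
Table 2
\end{center}

\begin{lem}\label{lem-table}
The involutions of Table~2 are admissible and satisfy~\eqref{eq-cond}.
\end{lem}
\begin{proof}
Row by row, the space $K/(K\cap H)$ is locally a sphere, a Grassmannian of planes (twice), a quaternionic projective space, $E_6/(A_1\times A_5)$, and $E_7/(A_1\times D_6)$. Its rank is $1,2,2,1,4,4$, which agrees with the rank of $G/H$. So $\f b$ exists. In the only row with $\ell_0\neq0$, we have $2\rho-2\rho_c=e_1+e_2$, which is integral.

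The dimensions in the classical rows are immediate. For $\f e_{7(-25)}$ we have $\f p_\C=\mathbf{27}\oplus\mathbf{27}^*$, and $\mathbf{27}=(\mathbf1,\mathbf{15})\oplus(\mathbf2,\mathbf6)$ under $A_1\times A_5$. For $\f e_{8(-24)}$, the space $\f p_\C$ consists of two copies of $\mathbf{56}$, and $\mathbf{56}=(\mathbf1,\mathbf{32})\oplus(\mathbf2,\mathbf{12})$ under $A_1\times D_6$. In both cases $\alpha^\vee(-1)$ acts by $-1$ exactly on the summands involving $\mathbf2$. This gives the last two rows, and~\eqref{eq-cond} is read off from the table.
\end{proof}

\end{document}
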